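\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathscr A}\newcommand{\cB}{\mathscr B}\newcommand{\cC}{\mathscr C}
\newcommand{\cF}{\mathscr F}\newcommand{\cI}{\mathscr I}\newcommand{\cO}{\mathscr O}
\newcommand{\cP}{\mathscr P}\newcommand{\cQ}{\mathscr Q}\newcommand{\cU}{\mathscr U}
\newcommand{\gB}{\mathfrak B}\newcommand{\gF}{\mathfrak F}
\newcommand{\bv}{\mathbf v}\newcommand{\wt}{\widetilde}\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\RHom}{RHom}
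\DeclareMathOperator{\mult}{mult}\DeclareMathOperator{\disc}{disc}\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title[Rigid bundles and root multiplicities]{Rigid bundles on hyperk\"ahler manifolds of type $K3^{[n]}$ and Kac--Moody root multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below, in terms of $c_1/r$, the discriminant of a slope stable modular vector bundle of rank $r$ on a hyperk\"ahler (HK) manifold $X$ of type $K3^{[n]}$. Whenever the bound is smaller than $r^2c_2(X)/12$ we classify the bundles that attain it. They are rigid and atomic, and they are counted by root multiplicities of hyperbolic Kac--Moody algebras of rank two. We deduce that every stable atomic bundle whose extended Mukai vector has negative square is rigid. O'Grady's rigid bundles are the simplest case: every fine Kronecker moduli space of dimension $n$ gives a series of rigid stable bundles on general polarized varieties of type $K3^{[n]}$, and his series comes from $\PP^n$.
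\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
The stable bundles on a $K3$ surface whose Mukai vector has negative square are completely understood. The square is $-2$, the bundle is rigid, and it is determined by its Mukai vector \cite{Mu87}. O'Grady \cite{OG22,OG24} constructed analogous bundles, of rank $r_0^n$, on general polarized HK varieties of type $K3^{[n]}$, and proved that they are unique. He asked whether his list comes close to containing all rigid stable bundles on such varieties. He also noted that he knew no stable projectively hyperholomorphic bundle on them whose discriminant is not a multiple of $c_2(X)$.

The higher dimensional counterpart of the Mukai vector is the extended Mukai vector of an atomic sheaf, due to Beckmann \cite{Be} and Markman \cite{Ma24}. Several positive dimensional components of moduli spaces of modular bundles have since been described \cite{Bo,OG26a,OG26c,BBMVZ}; see the survey \cite{OG26b}.

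Here we treat the case of negative square, in all dimensions and all ranks. O'Grady's bundles turn out to be one series among many. The series are indexed by roots of Kac--Moody algebras, and uniqueness is replaced by a count of root multiplicities.

\subsection{The main results}
Throughout, $X$ is a HK manifold of type $K3^{[n]}$ with $n\ge2$, $q$ is its Beauville--Bogomolov--Fujiki form, and stable means slope stable. A K\"ahler class $\omega$ is \emph{generic} if $q(\omega,\xi)\ne0$ for all nonzero $\xi\in\NS(X)$. For example, an ample class on a variety of Picard number one is generic.

For a torsion free sheaf $E$ of rank $r$ let $\lambda(E):=c_1(E)/r$ and $\Delta(E):=c_1(E)^2-2r\ch_2(E)$. The sheaf is \emph{modular} \cite{OG22} if there is a number $d(E)$ such that $\int\Delta(E)\nu^{2n-2}=d(E)(2n-3)!!\,q(\nu)^{n-1}$ for all $\nu\in H^2(X)$. In that case we let
\begin{equation}
s(E):=\frac{n+3}{4}-\frac{d(E)}{2r^2}.
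\end{equation}
Thus $s(E)>0$ if and only if $\int\Delta(E)\omega^{2n-2}<\frac{r^2}{12}\int c_2(X)\omega^{2n-2}$. An atomic bundle is modular, and its extended Mukai vector, normalized to have rank one, has square $-2s(E)$.

Let $\wt\Lambda$ be Markman's Mukai lattice of $X$ \cite[\S9]{Ma11}. It is even and unimodular of signature $(4,20)$, and $H^2(X;\ZZ)=v_X^\perp$ for a primitive $v_X\in\wt\Lambda$ of square $2n-2$. We give $\Gamma:=\ZZ\oplus\wt\Lambda\oplus\ZZ$ the pairing $\la(r,x,y),(r',x',y')\ra=xx'-ry'-r'y$, and we call $r$ the rank of $(r,x,y)$. For $\nu\in\wt\Lambda_\QQ$ let $e^\nu(r,x,y):=(r,x+r\nu,y+x\nu+r\nu^2/2)$. For $\lambda\in H^2(X;\QQ)$ and $s\in\QQ_{>0}$ let
\begin{equation}
\bv:=(0,v_X,1-n),\qquad N(\lambda,s):=\Gamma\cap\big(\QQ\bv+\QQ\, e^{\lambda-v_X/2}(1,0,s)\big).
\end{equation}
This is a hyperbolic lattice of rank two. Up to isometry, the pair $(N(\lambda,s),\bv)$ does not change if we change the sign of $v_X$ or add an integral class to $\lambda$.

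\begin{dfn}
The lattice $N=N(\lambda,s)$ is a \emph{wall} if it contains $w\notin\QQ\bv$ with $w^2\ge-2$ and $|\la w,\bv\ra|\le n-1$. We let $s(\lambda)$ be the largest $s$ for which $N(\lambda,s)$ is a wall, and $s(\lambda):=0$ if there is none.

The lattice $N$ is of \emph{Kronecker type} $(m;a,b)$ if the sublattice generated by its $(-2)$-vectors has a basis $\rho_1,\rho_2$ such that
\[
\rho_1^2=\rho_2^2=-2,\qquad \la\rho_1,\rho_2\ra=m\ge3,\qquad \bv=a\rho_1+b\rho_2,\quad a,b\in\ZZ_{>0}.
\]
In that case $\mult N$ is the multiplicity of the root $(a,b)$ of the Kac--Moody algebra with Cartan matrix $\left(\begin{smallmatrix}2&-m\\-m&2\end{smallmatrix}\right)$. Otherwise $\mult N:=0$.
\end{dfn}

In the Kronecker case $a,b$ are coprime, $n=mab-a^2-b^2+1$, and $\mult N>0$. The multiplicity does not depend on the basis, by invariance under the Weyl group.

\begin{thm}\label{thm:main}
Let $\omega$ be a K\"ahler class on $X$ and let $\lambda\in\NS(X)_\QQ$.
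\begin{enumerate}
\item[(a)] Every $\omega$-stable modular vector bundle $E$ with $\lambda(E)=\lambda$ satisfies $s(E)\le s(\lambda)$.
\item[(b)] Suppose that $s(\lambda)>0$, and call such a bundle \emph{extremal} if $s(E)=s(\lambda)$. If $\omega$ is generic, the number of isomorphism classes of extremal bundles, of all ranks, is
\[
\mult N(\lambda,s(\lambda)).
\]
Each of them is atomic and satisfies $H^1(X,End\,E)=0$. Their Chern characters are linearly independent.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:atomic}
Let $E$ be an $\omega$-stable atomic vector bundle on $X$ whose extended Mukai vector has negative square. Then $H^1(X,End\,E)=0$, and $N(\lambda(E),s(E))$ is of Kronecker type.

For $\lambda\in\NS(X)_\QQ$ and $s>0$ there are at most $\mult N(\lambda,s)$ such bundles with $\lambda(E)=\lambda$ and $s(E)=s$. There is a constant $c(n)>0$ such that there are exactly $\mult N(\lambda,s)$ whenever $\omega$ is generic and $s<c(n)$.
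\end{thm}

Let $K(m;a,b)$ be the moduli space of stable representations, of coprime dimensions $(a,b)$, of the Kronecker quiver with $m$ arrows. It is smooth and projective, its cohomology is algebraic, and its Picard group has an ample generator $\eta$, see \cite{Dr,KW}.

\begin{thm}\label{thm:examples}
Let $m\ge3$, and let $a,b$ be coprime positive integers with $n=mab-a^2-b^2+1\ge2$. Let $K=K(m;a,b)$. Let $\kappa$ be a positive integer such that
\begin{equation}\label{eq:kappa}
2\kappa+\frac{m^2-4}{2n-2}>\frac{n+3}{2}.
\end{equation}
There is an irreducible component of a moduli space of polarized varieties of type $K3^{[n]}$ whose general member carries a stable vector bundle $E$ with
\[
r(E)=\kappa^n\int_K\eta^n,\qquad s(E)=\frac{m^2-4}{(4n-4)\kappa^2},\qquad h^p(End\,E)=b_p(K)\ \text{ for all }p.
\]
In particular $H^1(End^0E)=H^2(End^0E)=0$.
\end{thm}

\subsection{Comments}
\subsubsection{Special cases}
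The bundles of \cite{OG24} have $s(E)=(n+3)/4r_0^2$, and $k=r_0$ in the notation of Lemma~\ref{lmm:lattice}. Hence they are extremal, of type $(n+1;1,1)$. Here $K=\PP^n$ and the multiplicity is one, so Theorem~\ref{thm:main} gives their uniqueness with no hypothesis on the rank. The type $(m;1,b)$ gives the Grassmannian $\mathrm{Gr}(b,m)$. The type $(3;2,3)$ occurs for $n=6$ and has multiplicity two.

\subsubsection{Rank and Chern classes}
Let $n=4$, and let $h$ be a polarization of square $2$ and divisibility $2$. The vector $\rho=(1,(h-v_X)/2,2)\in\Gamma$ has square $-2$ and is orthogonal to $\bv$. One finds $s(h/2)=1$, and $N(h/2,1)$ is of type $(4;1,2)$ with basis $\bv-2\rho,\rho$. This is the case $\kappa=1$, $K=\mathrm{Gr}(2,4)$ of Theorem~\ref{thm:examples}, so the extremal bundle has rank $2$.

If its discriminant were a multiple of $c_2(X)$, it would be $c_2(X)/7$. This class is not integral, because $c_2$ has degree $-3$ on the plane $C^{(2)}+p_1+p_2\subset S^{[4]}$, where $C$ is a smooth rational curve on a $K3$ surface $S$. Thus the discriminant is not a multiple of $c_2(X)$.

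\subsubsection{Polarized varieties}
Stability is an open condition on the K\"ahler class. Hence for arbitrary $\omega$ the number in Theorem~\ref{thm:main}(b) is an upper bound, and the other assertions hold unchanged. It follows that the exact count is valid for $\omega=h$ and $\lambda\in\QQ h$ on a dense Zariski open subset of each moduli space of polarized varieties $(X,h)$.

\subsubsection{What remains open}
For each $n$ there are finitely many deformation classes of pairs $(\lambda\bmod H^2(X;\ZZ),s)$ of Kronecker type with $s<s(\lambda)$. For these we prove only the upper bound of Theorem~\ref{thm:atomic}. We do not classify rigid bundles that are neither extremal nor atomic of negative square.

\subsection{Basic ideas}
As in \cite{OG22,OG24} we deform to a Lagrangian fibration, but we arrange that $c_1(E)$ vanishes on the fibres. Arinkin's Fourier--Mukai transform then associates to $E$ a spectral sheaf. (Bottini \cite{Bo} used this transform to pass from Lagrangian sheaves to bundles.) Intersecting the support of the spectral sheaf with nef divisors, which are known by Bayer and Macr\`i \cite{BM}, gives the inequality. If equality holds, the support lies in a fibre $Z$ of a birational contraction. This fibre is the nilpotent cone of a quiver variety, and it has $\mult N$ irreducible components by Crawley-Boevey and Van den Bergh \cite{CBV}.

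It remains to show that there are as many extremal bundles as components of $Z$. We use deformation quantization in both directions. Lusztig's perverse sheaves give enough sheaves on $Z$, and after semistable reduction their transforms are extremal bundles. Conversely, the transform turns a twistor deformation into a quantization of a neighbourhood of $Z$, as in the work of Toda \cite{To} and of Ben-Bassat, Block and Pantev \cite{BBP}. Extremal bundles become simple modules, and a computation of traces bounds their number. Since the two bounds agree, no trace is left for an infinitesimal deformation, and this gives rigidity.

The use of traces to count simple modules is borrowed from representation theory, see \cite{ES} and the argument of Baranovsky and Ginzburg reported in \cite{BL}. The answer is parallel to the conjecture of Bezrukavnikov and Losev \cite{BL} on quantized quiver varieties.

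\subsection{Outline of the paper}
Section~\ref{sec:def} shows that the problem is invariant under deformation. Section~\ref{sec:jac} introduces the Lagrangian fibration and proves the inequality. Section~\ref{sec:fibre} translates the extremal case into a problem about sheaves on $Z$, which is solved in Section~\ref{sec:quant}. The three theorems are proved in Section~\ref{sec:proofs}.

\section{Modular bundles and their deformations}\label{sec:def}
\subsection{Summary of results}
We recall some notation from \cite{Ta,Be}. Let $\wt H(X):=\QQ\alpha\oplus H^2(X;\QQ)\oplus\QQ\beta$. The form $\wt q$ extends $q$, the vectors $\alpha,\beta$ are isotropic and orthogonal to $H^2$, and $\wt q(\alpha,\beta)=-1$. The Looijenga--Lunts--Verbitsky algebra $\mathfrak{so}(\wt H(X))$ acts on $H^*(X;\QQ)$. Multiplication by $\nu\in H^2$ corresponds to the operator $\alpha\mapsto\nu$, $\nu'\mapsto q(\nu,\nu')\beta$, $\beta\mapsto0$, whose exponential we denote by $e^\nu$. A sheaf $E$ is \emph{atomic} if $v(E):=\ch(E)\sqrt{\td_X}$ has the same annihilator as a nonzero vector of $\wt H(X)$. We identify $\wt H(X)$ with $\bv^\perp\subset\Gamma_\QQ$ by $r\alpha+\nu+y\beta\mapsto e^{-v_X/2}(r,\nu,y)$.

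For $\xi\in H^*(X;\QQ)$ there is a homogeneous polynomial function $P_\xi$ of degree $n$ on the isotropic cone of $\wt H(X)$ such that
\[
P_\xi(e^\nu\alpha)=\int_X\xi\, e^{-\nu}.
\]
We have $n!\int\sqrt{\td_X}\,e^\nu=(q(\nu)/2+(n+3)/4)^n$. Hence a torsion free sheaf $E$ of rank $r$ is modular with $s(E)=s$ if and only if
\begin{equation}\label{eq:modular}
\int_Xv(E)e^{\nu-\lambda(E)}=\frac r{n!}\Big(\frac{q(\nu)}2+s\Big)^n+(\text{terms of degree}\le2n-3\text{ in }\nu).
\end{equation}
If $E$ is atomic there is no error term. Its extended Mukai vector is $\wt v(E)=e^{\lambda(E)}(\alpha+s(E)\beta)$, and $P_{v(E)}(x)=\frac r{n!}(-\wt q(\wt v(E),x))^n$.

\begin{lmm}\label{lmm:lattice}
Let $\lambda\in H^2(X;\QQ)$, and let $k$ be the least positive integer such that $q(k\lambda,H^2(X;\ZZ))\subset\ZZ$.
\begin{enumerate}
\item[(a)] Finitely many of the lattices $N(\lambda,s)$ are walls. For each wall, $s\le(n+3)/4k^2$ and $|\disc N(\lambda,s)|\le(n-1)(n+3)$. A lattice of Kronecker type is a wall.
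\item[(b)] For every $d$ there is $c(n,d)>0$ such that, if $|\disc N(\lambda,s)|\le d$ and $0<s<c(n,d)$, then $s(\lambda)\in\{0,s\}$.
\end{enumerate}
\end{lmm}

The next statement comes from Verbitsky's curvature computation in \cite{Ve96}. A K\"ahler class $\omega$ determines a hyperk\"ahler metric. We let $\omega'$ be its K\"ahler class for a complex structure that anticommutes with the given one. Thus $q(\omega')=q(\omega)$, and $\omega'$ is orthogonal to $H^{1,1}(X)$.

\begin{prp}\label{prp:curvature}
Let $E$ be an $\omega$-stable reflexive sheaf. Then
\[
\int_X\Delta(E)\,\big(\omega^{2n-2}-(\omega')^{2n-2}\big)\ge0.
\]
Equality holds if and only if the trace free part of the Hermite--Einstein curvature is $SU(2)$-invariant. If equality holds and $q(c_1(E),\omega)=0$, then $E$ extends to the twistor space of $\omega$, and its singular set is trianalytic.
\end{prp}

For $\lambda\in H^2(X;\QQ)$ let $\gB(X,\omega,\lambda)$ be the set of isomorphism classes of $\omega$-stable holomorphic $\PP^{r-1}$-bundles with modular discriminant and characteristic class $r\lambda\in H^2(X;\ZZ/r)$. Here $r$ runs over the positive integers for which $r\lambda$ is integral. This set depends only on $\lambda$ modulo $H^2(X;\ZZ)$. If $\lambda\in\NS(X)_\QQ$, it is the set of $\omega$-stable modular vector bundles with $\lambda(E)=\lambda$. Note that $End\,E$ and $\ch(E)e^{-\lambda(E)}$ make sense for projective bundles.

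\begin{prp}\label{prp:transport}
Let $\omega_1,\omega_2$ be generic K\"ahler classes on $X_1,X_2$, and let $p$ be a parallel transport operator from $X_1$ to $X_2$. There is a bijection $\gB(X_1,\omega_1,\lambda)\to\gB(X_2,\omega_2,p(\lambda))$, given by deformation along one path, which preserves the numbers $h^i(End\,E)$.
\end{prp}

\subsection{Proof of Lemma~\ref{lmm:lattice}}
All the $N(\lambda,s)$ lie in the lattice $L:=\{(r,x,y)\in\Gamma\mid x-r\lambda\in\QQ v_X\}$. It has a basis $\bv,u,w_1$, where $u=(0,0,1)$ and $w_1$ has rank $k$. Let $Q(w):=(2n-2)w^2-\la w,\bv\ra^2$, which is $2n-2$ times the square of the projection of $w$ to $\bv^\perp$. Let $w\equiv iw_1+cu\pmod{\bv}$ with $i>0$ and $Q(w)<0$. Then $w\in N(\lambda,s)$, where
\begin{equation}\label{eq:sw}
Q(w)=i^2Q(w_1)-(4n-4)kic,\qquad s=\frac{-Q(w)}{(4n-4)i^2k^2}=\frac{-Q(w_1)}{(4n-4)k^2}+\frac c{ik}.
\end{equation}
In particular $i$ divides $Q(w)$. If $w$ defines a wall then $-Q(w)\le d_0:=(n-1)(n+3)$. This gives the assertions about walls in (a).

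For a lattice of Kronecker type choose $\rho_1,\rho_2$ with $a+b$ minimal. Then $\la\rho_i,\bv\ra\ge0$, since otherwise a reflection lowers $a+b$. As $a\la\rho_1,\bv\ra+b\la\rho_2,\bv\ra=2n-2$, one of the $\rho_i$ defines a wall.

For (b) let $w$ generate $N(\lambda,s)/\ZZ\bv$. Then $i\le-Q(w)\le d$, so $k$ is large if $s$ is small. Suppose that $N(\lambda,s')$ is a wall with $s'\ne s$. By \eqref{eq:sw} we have $|s-s'|\ge1/(dd_0k)$, while $s$ and $s'$ are at most $\max(d,d_0)/k^2$. This is impossible for large $k$.\qed

\subsection{Proof of Propositions~\ref{prp:curvature} and~\ref{prp:transport}}
By \cite{BS} the sheaf $E$ has a Hermite--Einstein metric with square integrable curvature. Its Chern--Weil forms compute $\Delta(E)$ by \cite[\S3]{SW}. The trace free curvature is a primitive $(1,1)$-form. Write it as $R_0+R_1$, where $R_0$ is $SU(2)$-invariant and $R_1$ is orthogonal to the invariant forms. For the second complex structure $R_0$ is primitive of type $(1,1)$, and $R_1$ is of type $(2,0)+(0,2)$. The pointwise Hodge--Riemann relations give, with one positive constant $C$,
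\[
\int\Delta(E)\omega^{2n-2}=C(\|R_0\|^2+\|R_1\|^2),\qquad \int\Delta(E)(\omega')^{2n-2}=C(\|R_0\|^2-\|R_1\|^2).
\]
This proves the first two assertions of Proposition~\ref{prp:curvature}. If moreover $q(c_1(E),\omega)=0$, the whole curvature is invariant, so $E$ is hyperholomorphic. The last assertion is then \cite[Claim~3.16, Theorem~3.19]{Ve97}; see also \cite[\S6]{Ma20}.

The same computation applies to stable projective bundles, which have Hermite--Einstein connections by \cite{AB}. Equality holds in the modular case. Therefore $\gB(X,\omega,\lambda)$ is a set of gauge classes of irreducible connections with $SU(2)$-invariant curvature, and it is constant along the twistor line of $\omega$. So are the numbers $h^i(End\,E)$, by \cite[\S8]{Ve96}.

The twistor line of a generic class contains manifolds with trivial Picard group. On such a manifold stability does not depend on the K\"ahler class. Two marked manifolds with trivial Picard group, in the same component of the moduli space, are joined by a chain of twistor lines that meet at such manifolds, see \cite[\S\S3 and~5]{Hu}. Proposition~\ref{prp:transport} follows.\qed

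\section{Modular bundles on a compactified Jacobian}\label{sec:jac}
\subsection{Contents of the section}
We deform $(X,\lambda)$ to a relative compactified Jacobian $J$, and we compute the ample cone and the cohomological Fourier--Mukai transform of $J$. The main result is Proposition~\ref{prp:spectral}.

\subsection{The variety $J$}
Let $\lambda\in H^2(X;\QQ)$. By Eichler's criterion we may write $\wt\Lambda=U\oplus\Lambda$ and $\Lambda=U'\oplus\Lambda'$, where $U,U'$ are hyperbolic planes and $v_X,\lambda\in\Lambda'_\QQ$. Let $H:=v_X$ and $\mu:=\lambda+\mu'$, where $\mu'\in U'$ is primitive and $\mu^2<-2n$. We are free to take $\mu^2$ as negative as we wish.

Let $S$ be a $K3$ surface with $H^2(S;\ZZ)=\Lambda$ and $\NS(S)=\Lambda\cap(\QQ H+\QQ\mu)$. Every class in $\NS(S)$ is of the form $xH+y\mu$ with $y\in\ZZ$. If its square is at least $-2$ and $y\ne0$, then $|x|>1$. Hence we may assume that $H$ is ample, and then all curves in $|H|$ are integral.

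Let $J$ be the moduli space of stable sheaves on $S$ with Mukai vector $v_J=(0,H,1-n)$. Let $\pi\colon J\to|H|=\PP^n$ be the support map. Its fibres are the compactified Jacobians of degree zero, and they are integral. We identify $H^2(J;\ZZ)$ with $v_J^\perp\subset H^*(S;\ZZ)$, choosing the sign so that $f:=c_1(\pi^*\cO(1))=(0,0,-1)$. For $\nu\in\RR\mu$ let $\theta_\nu:=e^{\nu-H/2}(1,0,0)$. Then
\[
q(\theta_\nu,f)=1,\qquad q(\theta_\nu,\theta_{\nu'})=-(\nu-\nu')^2/2.
\]
We set
\begin{equation}
\theta:=\theta_\mu,\qquad \ell_s:=\theta-sf,\qquad D_s:=\theta+sf.
\end{equation}

Identify $\wt\Lambda=U\oplus\Lambda$ with $H^*(S;\ZZ)$, and choose $\gamma\in\Lambda$ with $\gamma\cdot H=1-n$. The isometry $e^\gamma$ takes $v_X$ to $v_J$, and $\mu$ to $\mu+\tau f$, where $\tau:=-\gamma\cdot\mu$. After composing with $-\mathrm{id}_U$ if necessary, it restricts to a parallel transport operator from $X$ to $J$ \cite[Theorem~9.8]{Ma11}. Until the end of Section~\ref{sec:quant} we let
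\begin{equation}
X=J,\qquad\lambda=\mu+\tau f,\qquad\ov\tau:=\tau+\tfrac{n+1}2.
\end{equation}
By construction, $(N(\lambda,s),\bv)$ is isometric to $\big(H^*(S;\ZZ)\cap(\QQ v_J+\QQ\ell_s),v_J\big)$, by an isometry that preserves ranks. We identify the two.

\begin{lmm}\label{lmm:nef}
The class $\theta_\nu+sf$ is ample for $s>(n+3)/4$, and $D_s$ is ample for $s>s(\lambda)$. If $s=s(\lambda)>0$, then $D_s$ is nef and big, and $\ell_s^\perp$ is the only wall of the nef cone that contains it.
\end{lmm}
\begin{proof}
By \cite[Theorem~12.1]{BM} the ample cone is a chamber of the positive cone. The walls are orthogonal to the projections $\ov w\in v_J^\perp$, of negative square, of the algebraic Mukai vectors $w=(r,xH+y\mu,z)$ with $w^2\ge-2$ and $|\la w,v_J\ra|\le n-1$. We have $-(n+3)/2\le q(\ov w)<0$.

If $r=0$ then $q(\ov w)=y^2\mu^2$, which is impossible. So we may assume $r>0$. Then $\ov w=r(\theta_{y\mu/r}-s'f)$ with $0<s'\le(n+3)/4r^2$. Since $f$ is nef and $q(f,\ov w)=r$, the ample cone is the chamber on which all these $\ov w$ are positive. Now
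\begin{equation}\label{eq:ball}
q(\theta_\nu+sf,\ov w)=r\big(s-s'-\tfrac12(\nu-y\mu/r)^2\big).
\end{equation}
This gives the first assertion. If $\nu=\mu$ and $y\ne r$, the right hand side is positive for all $s\ge0$, because $-\mu^2>(n+3)/2$. The vectors with $y=r$ are exactly those that make $N(\lambda,s')$ a wall.
\end{proof}

\begin{rmk}\label{rmk:suitable}
We will use two facts about stability near $f$.

(a) Let $E$ be torsion free and $h$ ample. For a saturated subsheaf $G$ with $0<r(G)<r(E)$ let $\xi=\lambda(G)-\lambda(E)$. Suppose that $(q(\xi,f),q(\xi,h))$ is lexicographically negative for all such $G$. Then $E$ is stable for $f+\epsilon h$, for all small $\epsilon>0$. Indeed the $\omega$-slope of $G$ is a fixed positive multiple of $q(\lambda(G),\omega)$, the numbers $q(\xi,f)$ have bounded denominators, and the numbers $q(\xi,h)$ are bounded above.

(b) Fix $r(E)$ and $d(E)$. By \cite[Proposition~3.6]{OG22} there is a constant $A$ with the following property. Suppose that $q(\xi,h)$ and $q(\xi,f)$ have the same sign for all $\xi\in\NS(J)$ with $-A\le q(\xi)<0$. Then every $h$-stable modular bundle with these invariants is semistable on the general fibre of $\pi$. If $\mu^2<-A$, the computation \eqref{eq:ball} shows that the hypothesis holds for all $h=\theta_\nu+sf$ with $s\gg0$. These classes span an open cone, so the conclusion also holds for the generic K\"ahler classes in that cone.
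\end{rmk}

\subsection{The Fourier--Mukai transform}
By Arinkin \cite{Ar} (see \cite{ADM} for this family), the Poincar\'e bundle, trivialized along the zero sections, extends to a Cohen--Macaulay sheaf $\cP$ on $J\times_{\PP^n}J$. It is flat over both factors, and it is the kernel of an autoequivalence $\Phi$ of $D^b(J)$. The sheaf $\cP_y=\Phi(\cO_y)$ is Cohen--Macaulay of rank one on the fibre through $y$. The functor $\Phi$ is linear over $\PP^n$. On a smooth fibre it identifies sheaves of finite length with homogeneous bundles, that is, with iterated extensions of line bundles in $\mathrm{Pic}^0$ \cite{Mu81}.

\begin{lmm}\label{lmm:depth}
The functor $\Phi$ is exact on the category of sheaves whose support is finite over $\PP^n$. For such a sheaf $F$, the projective dimension of $\Phi(F)$ at $x$ equals that of $\pi_*F$ at $\pi(x)$. In particular $\Phi(F)$ is torsion free, reflexive or locally free if and only if $\pi_*F$ is.
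\end{lmm}
\begin{proof}
We have $\Phi(F)=p_{2*}(p_1^*F\otimes\cP)$. There are no higher derived functors, by flatness and finiteness. The depth of $p_1^*F\otimes\cP$ at $(y,x)$ is $n+\mathrm{depth}_yF$, and this gives the projective dimension. The last assertion follows because $\pi$ is flat.
\end{proof}

By Taelman \cite[\S4]{Ta} there is a Hodge isometry $\psi$ of $\wt H(J)$ such that, for all $\xi\in H^*(J;\QQ)$ and $A\in\mathfrak{so}(\wt H(J))$,
\begin{equation}\label{eq:taelman}
P_{\Phi(\xi)}=\pm P_\xi\circ\psi,\qquad \Phi(A\xi)=(\psi^{-1}A\psi)\Phi(\xi).
\end{equation}

\begin{lmm}\label{lmm:psi}
After composing $\Phi$ with the inversion of $J$ and changing the sign of $\psi$ if necessary, the sign in \eqref{eq:taelman} is $+$ and
\begin{equation}\label{eq:psi}
\psi(\beta)=-f,\qquad\psi(f)=\beta,\qquad\psi\big(e^\lambda(\alpha+s\beta)\big)=\ell_s+\ov\tau\beta\quad\text{for all }s.
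\end{equation}
On algebraic classes $\psi$ is the restriction of an isometry of $\Gamma$ that fixes $\bv$.
\end{lmm}
\begin{proof}
The polynomials of a point and of a fibre are $(-\wt q(\beta,\cdot))^n$ and $(-\wt q(f,\cdot))^n$. Since $\Phi$ exchanges these two classes up to sign, we may assume that $\psi(\beta)=-f$.

Let $s_0=(n+3)/4$. For $c\in\NS(S)\cap H^\perp$ let $\Sigma_c\subset J$ be the section $C\mapsto\cO_S(c)|_C$. A line in $\Sigma_c$ is dual to the projection of $v(\cO_S(c))$ to $v_J^\perp$, which is $\theta_c-s_0f$. By Grothendieck--Riemann--Roch, $v(\cO_{\Sigma_c}(j))=[\Sigma_c]e^{(j+(n+1)/2)f}$. The transform of $\cO_{\Sigma_c}$ is a line bundle, trivial on $\Sigma_0$. By the determinantal formula for $\cP$ its class is $\pm c$ modulo $f$, and hence it is $\pm c$. Using the inversion we make this sign $+$. Then \eqref{eq:taelman} gives
\[
\psi\big(e^{c+jf}(\alpha+s_0\beta)\big)=\pm\big(\theta_c-s_0f+(j+\tfrac{n+1}2)\beta\big).
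\]
Pairing with $\psi(\beta)$ shows that the sign is $+$. Both sides are polynomial in $(c,j)$, so the formula holds for rational $c$ and $j$. This proves \eqref{eq:psi}. The sign in \eqref{eq:taelman} is found by letting $\xi$ be the class of a point.

Write $\Gamma=\Lambda\oplus\la e_1,u_1\ra\oplus\la e_2,u_2\ra$. Here $e_1,u_1$ are the vectors $(1,0,0),(0,0,1)$ of $H^*(S;\ZZ)$, and $e_2,u_2$ are the corresponding vectors of $\Gamma$. Then $\bv=H+(1-n)(u_1+u_2)$. The formulas
\begin{gather*}
x\mapsto x-(x\cdot H)u_2\ \ (x\in\Lambda),\qquad u_1\mapsto-u_2,\qquad u_2\mapsto u_1,\\
e_1\mapsto-e_2+H+u_1+(1-n)u_2,\qquad e_2\mapsto e_1+u_2
\end{gather*}
define an isometry of $\Gamma$ that fixes $\bv$ and agrees with $\psi$ on $\alpha,\beta,f,\mu$. These vectors span the degenerate hyperplane $f^\perp$ in the algebraic part of $\wt H(J)$. An isometry is determined by its restriction to a degenerate hyperplane.
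\end{proof}

\subsection{The spectral sheaf}
If $s(\lambda)>0$, we let $g\colon J\to\ov J$ be the birational contraction defined by $D_{s(\lambda)}$. By Lemma~\ref{lmm:nef}, $f$ is ample on the fibres of $g$.

\begin{prp}\label{prp:spectral}
Let $E$ be a modular vector bundle on $J$ with $\lambda(E)=\lambda$ and $s(E)>0$, whose restriction to the general fibre is semistable. Then $s(E)\le s(\lambda)$. If equality holds, then $E\cong\Phi(F)$, where $F$ is a sheaf of pure dimension $n$ and $g$ contracts each component of its support to a point.
\end{prp}

Let $T\subset\PP^n$ be a general line. Then $J_T:=\pi^{-1}(T)$ is smooth of dimension $n+1$. For a sheaf $G$ on $J_T$ let
\[
\delta(G):=\frac1{(n-1)!}\int_{J_T}\ch(G)\sqrt{\td_J}\;e^{-\lambda}\,\theta^{n-1}.
\]
The next lemma is a variant of Langton's argument; compare \cite[Lemma~7.5]{OG22}.

\begin{lmm}\label{lmm:langton}
Let $F'$ be a sheaf on $J_T$, finite and flat over $T$, and let $E'=\Phi(F')$. Let $E$ be a vector bundle on $J_T$ that is isomorphic to $E'$ on the generic fibre. Then $\delta(E)\le\delta(E')$. If equality holds, then $E$ is also the transform of a sheaf that is finite and flat over $T$.
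\end{lmm}
\begin{proof}
The sheaf $E'$ is locally free on $J_T$ by Lemma~\ref{lmm:depth}. The class $\lambda$ vanishes on smooth fibres, because $q(\lambda,f)=0$. Hence $\delta(\cP_y)=0$ if $y$ lies in a smooth fibre, and then for all $y\in J_T$ by flatness. Since $\theta$ is ample on fibres, a sheaf of dimension at most $n-1$ on a fibre has $\delta\ge0$, with equality only if its dimension is at most $n-2$. The restriction of $E'$ to a fibre is an iterated extension of sheaves $\cP_y$. As the fibre is integral, every quotient of this restriction has $\delta\ge0$.

Twisting $E'$ by fibres does not change $\delta(E')$, so we may assume that $E\subset E'$. The sheaf $Q=E'/E$ is supported on fibres. If $z$ is a local parameter at a point of $T$, each $z^iQ/z^{i+1}Q$ is a quotient of the restriction of $E'$ to the fibre. Hence $\delta(E')-\delta(E)=\delta(Q)\ge0$.

Suppose that $\delta(Q)=0$ and $Q\ne0$. Then some $Q/zQ$ has positive rank on its fibre, and has $\delta=0$. Choose a quotient $Q'$ of $Q/zQ$ with $\delta(Q')=0$ and minimal positive rank. Dividing by the torsion subsheaf does not increase $\delta$, so we may take $Q'$ torsion free on the fibre. The first step of the filtration of $E'/zE'$ with nonzero image in $Q'$ gives an injection $\cP_y\to Q'$. Its cokernel has $\delta=0$. By minimality it has rank zero, so it has dimension at most $n-2$. Since $\cP_y$ is Cohen--Macaulay, $Q'\cong\cP_y$.

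The surjection $E'\to\cP_y$ is the transform of a surjection $F'\to\cO_y$, and it vanishes on $E$. We replace $F'$ by the kernel. This lowers the multiplicity of $Q$ along the fibres, so after finitely many steps $E=E'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:spectral}]
Let $s=s(E)$ and $r=r(E)$. On a general fibre $c_1(E)$ vanishes, and $\Delta(E)\theta^{n-2}=0$ by modularity. By \cite[Theorem~2]{Si} the restriction of $E$ to that fibre is homogeneous. So over a dense open subset of $\PP^n$, the complex $\Phi^{-1}(E)$ is a sheaf, finite and flat over the base. Extend it to a sheaf $F_0$ on $J$ of pure dimension $n$, with no new components of the support. Let $L$ be its support cycle. Then $\int_Lf^n=r$, and $F_0$ is finite and flat over a neighbourhood of a general line $T$.

We compute $\delta$ of $E':=\Phi(F_0)|_{J_T}$. Let $x=e^\lambda\alpha$ and $y=e^\lambda\theta$, so that $x+zy=e^{\lambda+z\theta}\alpha$ for $z\in\QQ$. By \eqref{eq:psi} we have $\wt q(\psi y,\beta)=\wt q(y,f)=1$. Hence the isotropic vector $\psi y$ equals $-e^\nu\alpha$ for some $\nu$. The vector $\psi x=\theta+\ov\tau\beta$ is orthogonal to $\psi y$, so it equals $e^\nu\theta$. Thus $\psi(x+zy)=-z\,e^{\nu-\theta/z}\alpha$. Since $\Phi$ commutes with multiplication by $f$, \eqref{eq:taelman} gives
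\[
\int_Jv(\Phi F_0)f^{n-1}e^{-\lambda-z\theta}=(-z)^n\int_Jv(F_0)f^{n-1}e^{-\nu+\theta/z}.
\]
Comparing the coefficients of $z^{n-1}$ we get $\delta(E')=-\int_Lf^{n-1}\theta$. On the other hand $\delta(E|_{J_T})=rs$, by \eqref{eq:modular}. So Lemma~\ref{lmm:langton} says that
\begin{equation}\label{eq:key}
\int_Lf^{n-1}D_s=\delta(E|_{J_T})-\delta(E')\le0.
\end{equation}
The class $L\cdot f^{n-1}$ is that of a nonzero effective curve. Hence $D_s$ is not ample, and $s\le s(\lambda)$ by Lemma~\ref{lmm:nef}.

Suppose that $s=s(\lambda)$. Then $D_s$ is nef and \eqref{eq:key} is an equality. For each component $L_i$ of $L$, the curve $L_i\cap J_T$ is therefore contracted by $g$. These curves are irreducible by Bertini's theorem, and they join two general points of $L_i$. So $g(L_i)$ is a point, and in particular $L$ is finite over $\PP^n$.

By the equality case of Lemma~\ref{lmm:langton}, $\Phi^{-1}(E)$ is a finite flat sheaf over an open subset of $\PP^n$ that contains $T$. The complement of this subset has codimension at least two. Extend the sheaf to a sheaf $F$ supported on $L$ with $\pi_*F$ reflexive. Then $\Phi(F)$ is reflexive by Lemma~\ref{lmm:depth}, and it is isomorphic to $E$ outside a subset of codimension at least two. Hence $\Phi(F)\cong E$.
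\end{proof}

\section{Sheaves on the Lagrangian fibre of the contraction}\label{sec:fibre}
\subsection{Summary of results}
In this section and the next we assume that $s:=s(\lambda)>0$, and we write $N=N(\lambda,s)$ and $\ell=\ell_s$.

Given $(m;a,b)$, let $R$ be the space of representations of the Kronecker quiver of dimension $(a,b)$, and let $G=(\GL_a\times\GL_b)/\CC^*$. Let $M$ be the Hamiltonian reduction of $T^*R$ by $G$, with respect to the stability condition that defines $K=K(m;a,b)$. It is a smooth symplectic variety that contains $T^*K$ as an open subset. A generator of the character group of $G$ gives an ample class $\eta$ on $M$. It restricts to the generator of $\mathrm{Pic}(K)$, and $c_1(K)=m\eta$.

The \emph{core} of $M$ is the locus of nilpotent representations. It is a projective Lagrangian subvariety, and $K$ is one of its components. The number of its components is the multiplicity of the root $(a,b)$ \cite[Theorem~1.1, Proposition~1.2]{CBV}.

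\begin{prp}\label{prp:fibre}
If $N$ is not of Kronecker type, all fibres of $g$ have dimension less than $n$. If $N$ is of Kronecker type, exactly one fibre $Z$ has dimension $n$. For a suitable basis $\rho_1,\rho_2$ the following hold.
\begin{enumerate}
\item[(a)] An analytic neighbourhood of $Z$ in $J$ is isomorphic to a neighbourhood of the core in $M$. In particular $Z$ has $\mult N$ components.
\item[(b)] Let $\kappa>0$ generate the group of ranks of the elements of $\ZZ\rho_1+\ZZ\rho_2$. Then $f|_Z=\kappa\eta$, and $\kappa\ov\tau-m/2$ is an integer.
\end{enumerate}
\end{prp}

Suppose that $N$ is of Kronecker type. For a sheaf $F$ supported set theoretically on $Z$, define numbers $a_j(F)$ by
\[
\int_Jv(F)e^{zf}=\sum_{j=0}^na_j(F)(z+\ov\tau)^{n-j}.
\]
Slope stability of sheaves of pure dimension $n$ on $Z$ is defined by the slope $a_1/a_0$.

\begin{dfn}
Let $\gF$ be the set of isomorphism classes of stable sheaves $F$ supported on $Z$ such that $\pi_*F$ is locally free and $a_1(F)=a_2(F)=0$.
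\end{dfn}

We fix an ample class $h$ with $q(h,\lambda)=0$, for instance $\theta_\nu+s'f$ with $\nu=-\tau\mu/\mu^2$ and $s'\gg0$. We let $\omega_\epsilon:=f+\epsilon h$. Note that $q(\omega_\epsilon,\lambda)=0$.

\begin{prp}\label{prp:dictionary}
Let $F$ be a sheaf of pure dimension $n$ supported on $Z$.
\begin{enumerate}
\item[(a)] If $F\in\gF$, then $\Phi(F)$ is an extremal bundle for $\omega_\epsilon$, for all small $\epsilon>0$. Conversely, if $\Phi(F)$ is an extremal bundle for some K\"ahler class, then $F\in\gF$.
\item[(b)] If $F$ is semistable and $a_1(F)=a_2(F)=0$, then its support cycle is a sum of support cycles of elements of $\gF$.
\item[(c)] If $F\in\gF$, then $\Phi(F)$ is atomic.
\end{enumerate}
\end{prp}

\subsection{Proof of Proposition~\ref{prp:fibre}}
By \cite[Theorems~1.2 and~5.1, Lemma~10.1]{BM} there are stability conditions $\sigma_0,\sigma_+$ on $S$ with the following properties. The first is general on a wall with lattice $N$, and the second lies in an adjacent chamber. We have $J\cong M_{\sigma_+}(v_J)$, compatibly with the Mukai isomorphisms. The fibres of $g$ are the connected components of the S-equivalence classes with respect to $\sigma_0$.

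Near a polystable object $\bigoplus S_i^{\oplus m_i}$, the stack of $\sigma_0$-semistable objects is \'etale locally the stack of representations of the preprojective algebra of the Ext-quiver. Under this identification $\sigma_+$-stability becomes stability with respect to a character \cite{AS,Da}. If some $S_i$ is not spherical then it moves, and we get a positive dimensional family of isomorphic fibres. These have dimension less than $n$, because $g$ is semismall \cite{Ka06}.

By \cite[Proposition~6.3]{BM} there are at most two $\sigma_0$-stable spherical objects of the phase of $v_J$. There are two exactly when $N$ contains independent $(-2)$-vectors, and then their classes $\rho_1,\rho_2$ generate all $(-2)$-vectors of $N$. So a polystable object of class $v_J$ with spherical summands exists if and only if $N$ is of Kronecker type. It is $S_1^{\oplus a}\oplus S_2^{\oplus b}$, and its Ext-quiver is the double of the Kronecker quiver. This proves the first two assertions and (a).

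The ranks $(r_1,r_2)$ of $\rho_1,\rho_2$ are $\pm\kappa(b,-a)$, since $v_J$ has rank zero. Up to sign, $f$ is the determinant of the restriction of the universal object to a point of $S$. The group $\GL_a\times\GL_b$ acts on its fibre at $S_1^{\oplus a}\oplus S_2^{\oplus b}$ by the character $\det^{r_1}\otimes\det^{r_2}$. This character determines the line bundle near that point of the stack. Since $f|_Z$ is ample, $f|_Z=\kappa\eta$.

Complete $v_J$ to a basis $v_J,w$ of $\ZZ\rho_1+\ZZ\rho_2$, with $w=(\kappa,\kappa\mu+xH,y)$. Then $\la w,v_J\ra=(2x+\kappa)(n-1)$, and $\gamma\cdot(\kappa\mu+xH)=-\kappa\tau-x(n-1)$ is an integer. Hence $\kappa\ov\tau\equiv\la w,v_J\ra/2\pmod\ZZ$. Finally $\la w,v_J\ra^2-w^2v_J^2=m^2-4$, so $\la w,v_J\ra\equiv m\pmod2$.\qed

\subsection{Proof of Proposition~\ref{prp:dictionary}}
The curves contracted by $g$ are dual to multiples of $\ell$, and $\ov J$ has rational singularities. So the classes in $\ell^\perp$ come from $\ov J$ \cite[(12.1.3)]{KM}, and they vanish on $Z$. In other words $\nu|_Z=q(\nu,\ell)f|_Z$ for all $\nu\in H^2(J;\QQ)$. It follows that
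\[
P_{v(F)}(x)=\sum_ja_j(F)\big(-\wt q(\ell+\ov\tau\beta,x)\big)^{n-j}\big(-\wt q(\beta,x)\big)^j.
\]
By Lemma~\ref{lmm:psi} we get
\begin{equation}\label{eq:numerics}
\int_Jv(\Phi F)e^{\nu-\lambda}=\sum_ja_j(F)\Big(\frac{q(\nu)}2+s\Big)^{n-j}q(f,\nu)^j.
\end{equation}
Thus $\Phi(F)$ has rank $r=n!\,a_0$, and $\lambda(\Phi F)=\lambda+\frac{a_1}{na_0}f$. Suppose that $a_1=0$. By \eqref{eq:modular}, $\Phi(F)$ is modular if and only if $a_2=0$, and then $s(\Phi F)=s$. Moreover, since $q(f,\omega')=0$,
\begin{equation}\label{eq:defect}
\int\Delta(\Phi F)\big(\omega^{2n-2}-(\omega')^{2n-2}\big)=-2r(2n-2)!\;a_2(F)\Big(\frac{q(\omega)}2\Big)^{n-2}q(f,\omega)^2.
\end{equation}

Next we compare the two notions of stability. A subsheaf of $F$ gives a subsheaf of $\Phi(F)$. So if $\Phi(F)$ is stable for some K\"ahler class, then $F$ is stable. Conversely let $F$ be stable, and let $E'\subset\Phi(F)$ be saturated, of intermediate rank. The generic fibre of $\Phi(F)$ is homogeneous. Hence $q(\lambda(E'),f)\le0$, and in case of equality the generic fibre of $E'$ is homogeneous too. In that case $E'=\Phi(F')$ for a saturated $F'\subset F$, by Lemma~\ref{lmm:depth}. Then $\lambda(E')-\lambda(\Phi F)$ is a negative multiple of $f$. By Remark~\ref{rmk:suitable}(a), $\Phi(F)$ is $\omega_\epsilon$-stable for small $\epsilon$. This proves (a).

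(b) Let $F_i$ be the factors of a Jordan--H\"older filtration of $F$ by saturated subsheaves. Define $F_i\subset F_i^h$ by $\pi_*F_i^h=(\pi_*F_i)^{\vee\vee}$. The quotient has dimension at most $n-2$. So $F_i^h$ is stable, $a_1(F_i^h)=0$ and $a_2(F_i)\le a_2(F_i^h)$. The sheaf $E_i=\Phi(F_i^h)$ is reflexive and $\omega_\epsilon$-stable. By Proposition~\ref{prp:curvature} and \eqref{eq:defect} we have $a_2(F_i^h)\le0$. Since $\sum a_2(F_i)=0$, all these numbers vanish.

Consequently the singular set of $E_i$ is trianalytic, and the symplectic form is nondegenerate on its smooth locus. By Lemma~\ref{lmm:depth} this set is the inverse image of a proper closed subset of $\PP^n$. If it were not empty it would be coisotropic of positive codimension, a contradiction. Hence $F_i^h\in\gF$.

(c) Let $E=\Phi(F)$ and $\wt v=e^\lambda(\alpha+s\beta)$. The bundle $E$ is stable for an open set of K\"ahler classes. By Proposition~\ref{prp:curvature}, $v(E)e^{-\lambda}$ is annihilated by the corresponding copies of $\mathfrak{su}(2)$, and these generate $\mathfrak{so}(H^2(J;\RR))$. So $v(E)$ is annihilated by the common stabilizer of $\wt v$ and $\beta$. This is a maximal subalgebra of the stabilizer of $\wt v$.

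Let $A$ be multiplication by $D_s\in\ell^\perp$. It annihilates $v(F)$ and $\ell+\ov\tau\beta$, but not the vector $f\in\wt H(J)$. By \eqref{eq:taelman} and \eqref{eq:psi}, $\psi^{-1}A\psi$ annihilates $v(E)$ and $\wt v$, but not $\beta$. Hence the annihilator of $v(E)$ contains the stabilizer of $\wt v$. The latter is maximal in $\mathfrak{so}(\wt H(J))$, so the two are equal.\qed

\section{Quantization}\label{sec:quant}
\subsection{Summary of results}
We assume that $N$ is of Kronecker type, and we prove the following two statements.

\begin{prp}\label{prp:lower}
The support cycles of the elements of $\gF$ span $H_{2n}(Z;\QQ)$.
\end{prp}

\begin{prp}\label{prp:upper}
The set $\gF$ has at most $\mult N$ elements. If it has exactly $\mult N$, then $\Ext^1(F,F)=0$ for all $F\in\gF$.
\end{prp}

A \emph{quantization} of a smooth variety $V$ is a flat, $t$-adically complete sheaf of $\CC[[t]]$-algebras $\cA$ with $\cA/t\cA=\cO_V$, whose Poisson bracket is nondegenerate. A \emph{lattice} is a coherent $\cA$-module $\cF$ without $t$-torsion, and its \emph{reduction} is $\cF/t\cF$. The support of a reduction is coisotropic \cite{Ga}.

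Suppose that $Z\subset V$. We let $\cC(\cA)$ be the category of coherent $\cA$-modules supported on $Z$, with $t$ inverted. The support cycle of the reduction of a lattice defines an additive function on $\cC(\cA)$. It is effective and nonzero on nonzero objects, so $\cC(\cA)$ has finite length.

\subsection{Proof of Proposition~\ref{prp:lower}}
We identify $Z$ with the core of $M$. Let $\cA$ be the quantization of $M$ obtained from the differential operators on $R$ by quantum Hamiltonian reduction. A $G$-equivariant coherent $D$-module on $R$ with an invariant good filtration gives a lattice over $\cA$. Its reduction is the descent of the associated graded module \cite[\S2]{KR}.

The characteristic cycles of Lusztig's perverse sheaves on $R$ generate the group of top dimensional cycles on the nilpotent variety in $T^*R$ \cite[Theorem~1.1]{He}. Passing to $D$-modules and restricting to the stable locus, we see that the cycles of the objects of $\cC(\cA)$ span $H_{2n}(Z;\QQ)$. Hence so do the cycles of the simple objects.

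\emph{Every simple object has a lattice with pure semistable reduction.} Let $\cF$ be a lattice with reduction $F$, and let $B\subset F$ be a subsheaf with pure quotient $Q$. The kernel of $\cF\to Q$ is a lattice, whose reduction is an extension of $B$ by $Q$. First iterate this operation with $B$ the maximal subsheaf of dimension less than $n$, until the reduction is pure. Then iterate it with $B$ the maximal destabilizing subsheaf; this preserves purity.

Suppose that one of the two processes does not stop, and let $\cF^{(k)}$ be the successive lattices. Langton's argument \cite[proof of Theorem~2.B.1]{HL} involves only the reductions. It shows that from some point on, which we take to be $k=0$, the sheaves $B$ and $Q$ do not change and the extensions split. Then $\cF^{(0)}/\cF^{(k)}$ is flat over $\CC[t]/t^k$ with reduction $Q$. The inverse limit is a nonzero quotient lattice of $\cF^{(0)}$ with nonzero kernel. This contradicts simplicity.

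\emph{The Mukai vector of a reduction.} We use a theorem of Baranovsky and Ginzburg \cite{BG}; see also \cite[Corollary~3.6]{MD}. Let $F$ be the reduction of a lattice with Lagrangian support $Z$, and let $\mathrm{Per}(\cA)$ be the period of the quantization. The theorem says that the class $\ch_Z(F)\sqrt{\td_M}\,\exp(-\mathrm{Per}(\cA))$, in cohomology with supports in $Z$, is concentrated in degree $2n$. Hence it equals the support cycle $[L]$ of $F$.

The period of a quantum Hamiltonian reduction comes from a character of the Lie algebra of $G$ \cite[Theorem~5.4.1]{Lo}. So there is a constant $c$ with $v(F)=[L]e^{c\eta}$ for all reductions $F$. The $D$-module $\cO_R$ gives $F=\cO_K$, and $v(\cO_K)=[K]e^{c_1(K)/2}$. Thus $c=m/2$.

Now let $F$ be a semistable reduction of a simple object. By Proposition~\ref{prp:fibre}(b), $i:=\kappa\ov\tau-m/2$ is an integer. We regard $F(i\eta)$ as a sheaf on $J$. Then
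\begin{equation}\label{eq:twist}
v(F(i\eta))=[L]e^{\ov\tau f},
\end{equation}
so $a_j(F(i\eta))=0$ for $j>0$. By Proposition~\ref{prp:dictionary}(b), $L$ is a sum of cycles of elements of $\gF$.\qed

\subsection{Traces}
Let $V\subset J$ be the inverse image of an affine neighbourhood of $g(Z)$. Note that $H^i(V,\cO_V)=0$ for $i>0$, and that $b_{2n}(Z)=\mult N$.

\begin{prp}\label{prp:traces}
Let $\cA$ be a quantization of $V$. Then $\cC(\cA)$ has at most $b_{2n}(Z)$ simple objects. If it has exactly that many, then a simple object with endomorphism ring $\CC((t))$ has no nontrivial self-extensions.
\end{prp}
\begin{proof}
\emph{Step 1: passage to an algebra.} Let $\widehat V$ be the completion of $V$ along $Z$. By Kaledin \cite[Theorem~1.4]{Ka08} it carries a tilting generator $\cU_0$. This is a vector bundle without higher self-extensions such that $\RHom(\cU_0,-)$ is an equivalence onto the bounded derived category of finitely generated modules over $A_0=\End(\cU_0)$. The algebra $A_0$ is finite over the complete local ring of $\ov J$ at $g(Z)$.

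The bundle $\cU_0$ lifts to a locally free module $\cU$ over the completion of $\cA$. Let $\cB=End(\cU)$ and $A=H^0(\cB)$. Then $A$ is a flat deformation of $A_0$, and $\RHom(\cU,-)$ is an equivalence because it is one modulo $t$. It identifies complexes supported on $Z$ with complexes of $A$-modules whose cohomology is finite over $\CC[[t]]$.

Let $\cC'$ be the category of $A$-modules finite over $\CC[[t]]$, with $t$ inverted. Then $\cC(\cA)$ and $\cC'$ are hearts of finite length of two bounded t-structures on one triangulated category. They have the same Grothendieck group, and hence the same number of simple objects.

\emph{Step 2: the continuous traces $A\to\CC((t))$ form a space of dimension at most $b_{2n}(Z)$.} Let $C(-)$ denote the Hochschild chain complex over $\CC[[t]]$, formed with completed tensor products. A continuous trace is a linear form on $H_0(C(A))$.

Choose a finite affine cover of $\widehat V$. Let $\check C$ be the total alternating \v Cech complex of the presheaf $W\mapsto C(\cB(W))$. The natural map $C(A)\to\check C$ is a map of $t$-complete complexes without $t$-torsion. Modulo $t$ it is a quasi-isomorphism. This follows from the Morita invariance of Hochschild homology \cite{Ke}, applied on the \'etale neighbourhood where $\cU_0$ is defined, together with the theorem on formal functions. Hence $C(A)\to\check C$ is a quasi-isomorphism.

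For an affine open $W\subset\widehat V$ we have $H_i(C(\cB(W))/t)=\Omega^i_{\widehat V}(W)$. The Bockstein operator is the Koszul--Brylinski differential. The symplectic star identifies the resulting complex with the shifted de Rham complex $\Omega^\bullet_{\widehat V}(W)[2n]$, see \cite{Br}. Now replace each $C(\cB(W))$ by its d\'ecalage with respect to $t$. This operation is functorial and changes nothing after inverting $t$. The reduction of the d\'ecalage modulo $t$ is naturally quasi-isomorphic to the Bockstein complex \cite[Proposition~6.12]{BMS}.

We obtain a $t$-complete complex $\check C'$ without $t$-torsion, such that $\check C'[t^{-1}]=\check C[t^{-1}]$ and
\[
H_i(\check C'/t)=H^{2n-i}_{\rm dR}(\widehat V)=H^{2n-i}(Z;\CC).
\]
The last equality is Hartshorne's comparison theorem \cite{Ha}. So $\check C'$ is a perfect complex, and the rank of $H_0(\check C')$ is at most $b_{2n}(Z)$.

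\emph{Step 3: characters.} The characters of the simple objects of $\cC'$ are linearly independent continuous traces. This proves the first assertion.

Suppose that there are exactly $b_{2n}(Z)$ simple objects. Twist $\cU_0$ by a large negative multiple of $f$. By Serre vanishing we may then assume that the equivalence takes the simple objects of $\cC(\cA)$ into $\cC'$. Then it takes $\cC(\cA)$ into $\cC'$. Nested hearts of bounded t-structures are equal, so $\cC(\cA)\cong\cC'$.

Let $Y\in\cC'$ be simple with endomorphism ring $\CC((t))$, and let $Y'$ be a nontrivial self-extension. By Burnside's theorem it gives a surjection $A[t^{-1}]\to\End_{\CC((t))}(Y)[\varepsilon]/(\varepsilon^2)$. The coefficient of $\varepsilon$ in the matrix trace is a continuous trace on $A$. Consider the finite dimensional algebra through which $A[t^{-1}]$ acts on the sum of $Y'$ and all simple objects. This trace does not vanish on its radical, while all characters do. So there are more than $b_{2n}(Z)$ independent traces, contradicting Step~2.
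\end{proof}

\subsection{Proof of Proposition~\ref{prp:upper}}
Let $F_1,\dots,F_d\in\gF$ be distinct, and let $E_i=\Phi(F_i)$. Choose $\omega=\omega_\epsilon$ for which all the $E_i$ are stable. Since $q(\omega,\lambda)=0$, they extend to the twistor space of $\omega$. Let $t$ be a coordinate on the twistor line centred at $J$. Let $J_k$ and $E_{i,k}$ be the families modulo $t^k$. They are algebraic by GAGA.

\emph{Construction of a quantization.} The kernel of $\Phi^{-1}$ is $\cQ[n]$, where $\cQ=\mathscr Ext^n(\cP,\cO_{J\times J})$. For an affine open $W\subset J$ let $I_W:=p_{2*}(\cQ|_{W\times J})$. This is a quasi-coherent sheaf, and for a vector bundle $E$
\begin{equation}\label{eq:sections}
R\Gamma(W,\Phi^{-1}E)=R\Gamma(J,E\otimes I_W)[n].
\end{equation}
The sheaf $I_W$ is the image of the push-forward of $\cO_W$ under the equivalence with kernel $\cQ$. Hence $\RHom(I_W,I_{W'})=\cO(W')$ for affine $W'\subset W$.

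It follows that $I_W$ has compatible flat lifts $I_{W,k}$ to the $J_k$, unique up to isomorphism, and that the restriction maps lift. Moreover $\cA_k(W):=\End(I_{W,k})$ is a flat deformation of $\cO(W)$. For $W\subset V$ we may choose the lifted restriction maps compatibly with composition, because at each order the obstruction lies in $H^2(V,\cO_V)=0$. The $\cA_k$ then form a sheaf of algebras $\cA$ on $V$, and the $I_{W,k}$ form a sheaf of $\cA$-modules $\cI$ that deforms $\cQ|_{V\times J}$.

The Poisson brackets of the algebras $\cA_2(W)$ do not depend on any choice, and they are defined for all affine $W\subset J$. So they give a bivector on $J$, which is either zero or nondegenerate. Suppose that it is zero. Then $\cA_2(W)$ is commutative, and a point $y\in W$ on a smooth fibre of $\pi$ lifts to a homomorphism $\cA_2(W)\to\CC[t]/t^2$. The derived tensor product of $I_{W,2}$ with this module lifts the sheaf $\cQ|_{\{y\}\times J}$ to $J_2$. This sheaf is a line bundle on the fibre, so the fibre lifts to $J_2$. But the obstruction to lifting a Lagrangian submanifold in the twistor direction is the restriction of $\omega$, which is not zero. Hence $\cA$ is a quantization of $V$.

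\emph{The modules.} By \eqref{eq:sections}, the groups $H^n(J_k,E_{i,k}\otimes I_{W,k})$ define a lattice $\cF_i$ over $\cA$ with reduction $F_i$. The construction is functorial, and it gives isomorphisms
\begin{equation}\label{eq:ff}
\RHom_{J_k}(E_{i,k},E_{j,k})\xrightarrow{\ \sim\ }\RHom_{\cA_k}(\cF_i/t^k,\cF_j/t^k),
\end{equation}
because modulo $t$ these maps are induced by the equivalence $\Phi^{-1}$. In particular the objects $\cF_i[t^{-1}]$ are pairwise nonisomorphic, and their endomorphism ring is $\CC((t))$.

We claim that they are simple. A nonzero proper subobject gives a sublattice $\cF'\subset\cF_i$ whose quotient is a lattice. Its reduction is a subsheaf $F'\subset F_i$, and both $F'$ and $F_i/F'$ have dimension $n$. So $\Phi(F')\subset E_i$ has intermediate rank. Consider the complex $Rp_{2*}R\mathscr Hom_{\cA}(\cF',\cI)$ modulo $t^2$. By Grothendieck duality it is a lift to $J_2$ of a shift of the derived dual of $\Phi(F')$. Hence $\det\Phi(F')$ lifts to $J_2$, which means that $q(c_1(\Phi F'),\omega)=0$. This contradicts the stability of $E_i$.

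By Proposition~\ref{prp:traces} we get $d\le\mult N$. Suppose that $d=\mult N$. By the same proposition and \eqref{eq:ff}, the $\CC[[t]]$-module $\varprojlim H^1(J_k,End\,E_{i,k})$ is torsion. But it is free of rank $h^1(J,End\,E_i)$, because the cohomology of $End\,E_i$ has constant dimension along the twistor line. Hence $\Ext^1(F_i,F_i)=H^1(J,End\,E_i)=0$.\qed

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:atomic} and~\ref{thm:examples}}\label{sec:proofs}
\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:proofmain}
Consider finitely many $\omega$-stable modular bundles with $\lambda(E)=\lambda$. After perturbing $\omega$ we may assume that it is generic. Choose $J$, and a generic K\"ahler class on it, as in Remark~\ref{rmk:suitable}(b). By Proposition~\ref{prp:transport} our bundles deform to pairwise nonisomorphic stable modular bundles on $J$, which are semistable on the general fibre. Now (a) follows from Proposition~\ref{prp:spectral}.

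Suppose that the bundles are extremal. By Propositions~\ref{prp:spectral}, \ref{prp:fibre} and~\ref{prp:dictionary}(a), the lattice $N$ is of Kronecker type and the deformed bundles are transforms of elements of $\gF$. By Propositions~\ref{prp:lower} and~\ref{prp:upper}, the set $\gF$ has exactly $\mult N$ elements, and their cycles form a basis of $H_{2n}(Z;\QQ)$. Hence there are at most $\mult N$ extremal bundles on $X$.

Conversely, the bundles $\Phi(F)$ with $F\in\gF$ are extremal for all K\"ahler classes near some $\omega_\epsilon$. By Proposition~\ref{prp:transport} they give $\mult N$ extremal bundles on $X$, for every generic $\omega$. They are atomic by Proposition~\ref{prp:dictionary}(c), and $H^1(End\,E)=0$ by Proposition~\ref{prp:upper}.

The intersection form on the span of the components of $Z$ is definite, because $g$ is semismall \cite{dCM}. So the components have independent classes in $H^{2n}(J;\QQ)$. Therefore the vectors $v(F)$, $F\in\gF$, are linearly independent, and so are their transforms.\qed

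\subsection{Proof of Theorem~\ref{thm:atomic}}
We reduce to the extremal case by one more Fourier--Mukai transform.

\begin{lmm}\label{lmm:twisted}
Let $\Theta$ be an ample line bundle on $J$. Let $E$ be a $\Theta$-stable vector bundle that is homogeneous on the general fibre. For $j\gg0$ the transform $E_j:=\Phi(E\otimes\Theta^j)$ is a vector bundle, and it is stable for $\theta_0+s'f$ if $s'$ is large enough.
\end{lmm}
\begin{proof}
Local freeness follows from Serre vanishing and the flatness of $\cP$. On the geometric generic fibre, $E_j$ is an iterated extension of transforms of line bundles numerically equivalent to $\Theta^j$. These are simple semi-homogeneous bundles, so they are stable, and they have the same slope. Hence $E_j$ is semistable on the generic fibre. Moreover a saturated subsheaf of the same slope is an iterated extension of some of these bundles.

Let $G'\subset E_j$ be saturated of intermediate rank, and let $\xi=\lambda(G')-\lambda(E_j)$. We have just seen that $q(\xi,f)\le0$. By Remark~\ref{rmk:suitable}(a) it suffices to show that $q(\xi,f)=0$ implies $q(\xi,\theta_0)<0$. In that case $q(\xi,\theta_0)$ is the degree of $\xi$ on a line of the zero section $\Sigma_0$. Over a dense open subset of $\PP^n$, the sheaf $G'$ is the subbundle $\Phi(G\otimes\Theta^j)$, for a saturated $G\subset E$ with homogeneous generic fibre.

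Let $T$ be the geometric generic line of $\PP^n$, which we regard also as a line in $\Sigma_0$. Let $G_T\subset E_T$ be the restrictions to $J_T$. Since $q(\lambda(G)-\lambda(E),f)=0$ and $E$ is stable, $G_T$ has smaller $\Theta$-slope than $E_T$. By the Le~Potier--Simpson estimate and Grothendieck's lemma, as in \cite[proof of Theorem~4.4.1]{HL}, there is $j_0$ independent of $G$ such that
\begin{equation}\label{eq:lps}
\frac{h^0(G_T\otimes\Theta^j)}{r(G)}<\frac{\chi(E_T\otimes\Theta^j)}{r(E)}\qquad\text{for }j\ge j_0.
\end{equation}
The sheaf $\cP$ is trivial along the zero section, so $E_j|_T=\pi_*(E_T\otimes\Theta^j)$. The saturation of the image of $G'$ in it is $\pi_*(G_T\otimes\Theta^j)$. Hence
\[
\deg_T\det G'+r(G')\le h^0(G_T\otimes\Theta^j),\qquad \deg_T\det E_j+r(E_j)=\chi(E_T\otimes\Theta^j).
\]
Since $r(G')/r(E_j)=r(G)/r(E)$, the inequality \eqref{eq:lps} gives $\deg_T\xi<0$.
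\end{proof}

Consider finitely many stable atomic bundles $E$ with $\lambda(E)=\lambda$ and $s(E)=s>0$. As in Subsection~\ref{subsec:proofmain}, we may assume that they are bundles on $J$ that satisfy the hypotheses of Lemma~\ref{lmm:twisted}.

The bundles $E_j$ are atomic, with extended Mukai vector proportional to $\psi^{-1}e^{j\Theta}\wt v(E)$. By \eqref{eq:psi} the coefficient of $\alpha$ in this vector is $j\,q(\Theta,f)$. So all the $E_j$ have the same class $\lambda_j=\lambda(E_j)$, and
\[
s_j:=s(E_j)=\frac{s}{j^2q(\Theta,f)^2}.
\]
Both $\psi$ and $e^{j\Theta}$ are induced by isometries of $\Gamma$ that fix $\bv$. Hence $(N(\lambda_j,s_j),\bv)\cong(N(\lambda,s),\bv)$. For large $j$, Lemma~\ref{lmm:lattice}(b) gives $s(\lambda_j)\le s_j$. By Theorem~\ref{thm:main}(a) the $E_j$ are therefore extremal.

By Theorem~\ref{thm:main}(b) there are at most $\mult N(\lambda,s)$ of them, and $\Ext^1(E,E)=\Ext^1(E_j,E_j)=0$. In particular $N(\lambda,s)$ is of Kronecker type if there is at least one.

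Finally let $c(n):=c(n,(n-1)(n+3))$. If $s<c(n)$ and $N(\lambda,s)$ is of Kronecker type, then $s=s(\lambda)$ by Lemma~\ref{lmm:lattice}. The exact count then follows from Theorem~\ref{thm:main}(b).\qed

\subsection{Proof of Theorem~\ref{thm:examples}}
Consider the even lattice $\ZZ\rho_1\oplus\ZZ\rho_2\oplus\ZZ u$ with
\[
\rho_i^2=-2,\quad\la\rho_1,\rho_2\ra=m,\quad u^2=0,\quad\la u,\rho_1\ra=b\kappa,\quad\la u,\rho_2\ra=-a\kappa.
\]
It has rank three, so it embeds primitively in the sum of three hyperbolic planes, and hence in $\Gamma$. After an isometry of $\Gamma$ we have $u=(0,0,1)$. Then $a\rho_1+b\rho_2=(0,x,y)$ with $x$ primitive of square $2n-2$. After an isometry of $\wt\Lambda$ and a suitable $e^\nu$ with $\nu\in\wt\Lambda$, this vector is $\bv$. Therefore $\ZZ\rho_1\oplus\ZZ\rho_2=N(\lambda,s)$ for some $\lambda$ and $s$.

Our lattice of rank three is then the lattice $L$ in the proof of Lemma~\ref{lmm:lattice}. We have $k=\kappa$, and we may take $w_1\in N(\lambda,s)$, so that $Q(w_1)=4-m^2$. By \eqref{eq:sw} we get $s=(m^2-4)/((4n-4)\kappa^2)$. A vector $w$ that gives a larger value of $s$ has $c>0$ in \eqref{eq:sw}. By \eqref{eq:kappa} it satisfies
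\[
-Q(w)\ge m^2-4+(4n-4)\kappa>(n-1)(n+3),
\]
so it does not define a wall. Hence $s=s(\lambda)$.

Now pass to $J$. The basis in Proposition~\ref{prp:fibre} may differ from ours by reflections and by exchanging the two vectors. This does not change the Kronecker moduli space \cite{Dr}. The sheaf $F=\cO_K(i\eta)$, with $i$ as in \eqref{eq:twist}, belongs to $\gF$. Its transform has rank $\int_Kf^n=\kappa^n\int_K\eta^n$.

Since $K$ is Lagrangian, the local-to-global spectral sequence for $\Ext^*(F,F)$ has terms $H^p(K,\Omega_K^{p'})$. These vanish for $p\ne p'$, so the sequence degenerates and $\dim\Ext^p(F,F)=b_p(K)$.

Add an integral class to $\lambda$ so that $q(\lambda)>0$, and take $X$ very general with $\NS(X)_\QQ=\QQ\lambda$. Then $X$ is projective and its polarization is generic. By Proposition~\ref{prp:transport}, $\Phi(F)$ deforms to a stable vector bundle on $X$ with the required invariants. This bundle spreads out over a dense open subset of the corresponding component of the moduli space, after a generically finite base change.\qed

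\end{document}
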